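\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\d{\mathrm{d}}
\def\N{\mathcal{N}}\def\cG{\mathcal{G}}\def\cI{\mathcal{I}}\def\cV{\mathcal{V}}
\def\cF{\mathcal{F}}\def\cB{\mathcal{B}}\def\sP{\mathsf{P}}
\def\X{\mathbf{X}}\def\x{\mathbf{x}}\def\y{\mathbf{y}}\def\b{\mathbf{b}}\def\I{\mathbf{I}}
\def\bth{\boldsymbol{\theta}}\def\vt{\vartheta}\def\sF{\mathsf{F}}\def\sB{\mathsf{b}}
\def\eps{\varepsilon}\def\alg{\mathrm{alg}}
\newcommand{\rn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\mmse}{mmse}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{Long-time limits of adaptive Langevin diffusions:\\
Replica symmetry or marginal stability}
\author{Claude}
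\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the large-time behavior of the dynamical mean-field limit of Langevin
dynamics for Bayesian linear regression, with a prior that is either fixed or
learned along the trajectory. No mixing hypothesis is made, and the noise level
and sample ratio are arbitrary. We prove that every limit point is a local
equilibrium that obeys the fluctuation-dissipation relation and the TAP
equations, and that it is either a replica-symmetric fixed point or exactly
marginally stable. As a consequence, nonparametric empirical Bayes Langevin
dynamics learns any bounded prior from any start, at every noise level, once
$n/d>32/e^2$. When state evolution has several fixed points, it is generically
inconsistent, and Langevin dynamics with the true prior is miscalibrated. We also
construct priors for which Bayes-optimal Langevin dynamics fails for an
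exponentially long time while Approximate Message Passing recovers the signal.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a linear model $\y=\X\bth^*+\boldsymbol\eps\in\R^n$ with noise variance
$\sigma^2$, whose $d$ coefficients are drawn from an unknown law $g_*$. Given a
family of priors $g(\,\cdot\,,\alpha)$ and a penalty $Q$, the adaptive Langevin
diffusion
\begin{equation}\label{eq:dyn}
\begin{aligned}
\d\bth^t&=\Big[\sigma^{-2}\X^\top(\y-\X\bth^t)
+\big(\partial_\theta\log g(\theta^t_j,\widehat\alpha^t)\big)_{j=1}^d\Big]\d t
+\sqrt2\,\d\b^t,\\
\frac{\d}{\d t}\widehat\alpha^t&=\frac1d\sum_{j=1}^d
\nabla_\alpha\log g(\theta^t_j,\widehat\alpha^t)-\nabla Q(\widehat\alpha^t)
\end{aligned}
\end{equation}
attempts to learn the prior and sample the posterior in a single run \cite{FGSW}.
Fan, Ko, Loureiro, Lu and Shen \cite{F1}, building on \cite{CCM}, showed that on
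bounded time intervals (\ref{eq:dyn}) is described, as $n/d\to\delta$, by a scalar
process with memory given by dynamical mean-field theory (DMFT). Whether the
procedure works is a question about this process as $t\to\infty$.

For product priors, that question has been answered under hypotheses of rapid
mixing. The companion paper \cite{F2} assumes a log-Sobolev inequality (LSI), or
approximate time-translation invariance, and proves convergence to a
replica-symmetric fixed point. A similar hypothesis is made in \cite{FMWW} for
orthogonally invariant spin models. Even under an LSI, the general conclusion is
only that $\widehat\alpha^t$ reaches a critical point of the free energy, and the
lack of a consistency guarantee is noted in \cite{LD}. Rigorous descriptions of
the long-time dynamics at low temperature concern spherical models
\cite{BDG,Sel,HS}.

Statistical physics predicts a richer picture. A mean-field system should
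equilibrate on short time scales within a solution of the
Thouless-Anderson-Palmer (TAP) equations, and in a glassy phase this solution
should be marginally stable \cite{CK,Bir,ABC}. For Bayesian inference it is
predicted that glassiness makes Langevin dynamics worse than Approximate Message
Passing (AMP), even in part of the region where AMP recovers the signal
\cite{AFUZ,SM}.

We prove the following.
\begin{enumerate}
\item For all $\delta$ and $\sigma$, and possibly misspecified priors, every
large-time limit of the DMFT process is an equilibrium generalized Langevin
process in a frozen random field. It satisfies the TAP equations and a family of
stability inequalities, whose infinitesimal form is Plefka's condition
$\kappa\le1$ \cite{Ple} (Theorem \ref{thm:eq}).
\item If $\kappa<1$, the frozen field is the signal plus Gaussian noise, and the
limit solves the replica-symmetric equations. The only alternative is exact
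marginality, $\kappa=1$ (Theorem \ref{thm:rs}).
\item Over a nonparametric class of priors, (\ref{eq:dyn}) is globally consistent
if $\delta>32/e^2$, or if $\sigma$ exceeds an explicit threshold. It is
generically inconsistent when the state evolution of AMP has more than one fixed
point (Theorem \ref{thm:eb}), although other methods learn the prior efficiently
there \cite{FSWW}.
\item With the true prior, Langevin dynamics is miscalibrated throughout this same
region (Theorem \ref{thm:hard}). For every $\delta<1$ there is a prior for which
AMP is nearly exact and Langevin dynamics needs exponential time
(Theorem \ref{thm:gap}).
\end{enumerate}

Our starting point is that total entropy production is finite, so the dynamics is
eventually almost reversible. This idea appears in \cite{CDK} and, for Markov
chains, in \cite{LMRRW}. We combine it with the forward-backward martingale
decomposition of \cite{LZ}. The new observation is that the cavity field is adapted
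to both directions of time, which identifies the limit without any decay rate for
the memory kernel. The stability inequalities are proved with a Markovian embedding
like that of \cite{F2}. They are an analogue of the maximum property in
mode-coupling theory \cite{GS}.

For the second result we resample a small part of the Gaussian field in the DMFT
equations. Stable states were followed under perturbations of the disorder in
\cite{HS}, to show that algorithms cannot find them in spin glasses. In our model
stable states can be found, and the perturbation is used to compute their law.
Theorem \ref{thm:gap} is independent of the rest and uses a free energy barrier, as
in work on sparse problems \cite{BWZ,CMZ}.

Except in Theorem \ref{thm:gap}, the limit $t\to\infty$ is taken after
$n,d\to\infty$. We do not determine which marginal state is selected, and we do not
claim that the constant $32/e^2$ is optimal.

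\subsection*{Notational conventions}
We write $\beta=\sigma^{-2}$ and $\psi=\partial_\theta\log g$. The law of a random
variable $\xi$ is $\sP(\xi)$ and its $L^2$ norm is $\|\xi\|$. Euclidean norms are
$|\cdot|$, the $\N(0,\tau^2)$ density is $\varphi_\tau$, and
$\widehat c(\lambda)=\int_0^\infty e^{-\lambda t}c(t)\d t$. Constants $C,c>0$ do
not depend on $n,d$, and they depend on a time horizon only when a subscript shows it.

\section{Model and main results}

\subsection{Model and dynamical mean-field limit}

\begin{assumption}[Model]\label{as:model}
$n/d\to\delta\in(0,\infty)$. The entries of $\sqrt d\,\X$ are independent and
uniformly sub-gaussian, with mean 0 and variance 1. The pairs
$(\theta_j^*,\theta_j^0)$ are i.i.d., with moment generating function finite near 0,
and $\theta_j^*\sim g_*$. The noise is $\N(0,\sigma^2\I)$ with $\sigma>0$. These
variables and $\b$ are independent, and $\widehat\alpha^0=\alpha^0\in\R^K$ is fixed.
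\end{assumption}

\begin{assumption}[Prior model]\label{as:prior}
Each $g(\,\cdot\,,\alpha)$ is a positive probability density. The functions
$\log g$ and $Q\ge0$ are $C^3$, with bounded derivatives of orders two and three,
and $Q(\alpha)\to\infty$ as $|\alpha|\to\infty$. Moreover
$\limsup_{|\theta|\to\infty}\partial_\theta\psi(\theta,\alpha)<0$, uniformly over
compact sets of $\alpha$.
\end{assumption}

Both assumptions are in force from now on. A fixed prior is the case where $g$ does
not depend on $\alpha$. We call the start \emph{uninformative} if $\theta_j^0$ is
independent of $\theta_j^*$.

Let $\cG(\alpha,\sP)=\E_{\theta\sim\sP}\nabla_\alpha\log g(\theta,\alpha)-\nabla
Q(\alpha)$. The DMFT system of \cite{F1} is
\begin{align}
\d\theta^t&=[F^t+\psi(\theta^t,\alpha^t)]\d t+\sqrt2\,\d b^t,\qquad
\dot\alpha^t=\cG(\alpha^t,\sP(\theta^t)),\label{eq:dmft}\\
F^t&=\delta\beta(\theta^*-\theta^t)-\int_0^tR_\eta(t,s)(\theta^*-\theta^s)\d s+u^t,
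\label{eq:F}\\
R_\theta(t,s)&=\E\frac{\partial\theta^t}{\partial u^s},\qquad
R_\eta(t,s)=\delta\beta^2R_\theta(t,s)-\beta\int_s^tR_\theta(t,s')R_\eta(s',s)\d s'.
\label{eq:R}
\end{align}
Here $(\theta^*,\theta^0)$, the Brownian motion $b$ and the centered Gaussian
process $u$ are independent, and $\partial\theta^t/\partial u^s$ is the functional
derivative of the solution. The covariance of $u$ is
$C_\eta(t,s)=\beta^2\langle\zeta^t,\zeta^s\rangle$, where, in the Hilbert space
$L^2\oplus\R$,
\begin{equation}\label{eq:zeta}
w^t=(\theta^*-\theta^t,\sigma),\qquad
\zeta^t=\sqrt\delta\,w^t-\beta\int_0^tR_\theta(t,s)\zeta^s\d s.
\end{equation}
(In \cite{F1}, $w^t$ is replaced by a Gaussian process with the same Gram matrix.)
Write $F(\x)=\beta\X^\top(\y-\X\x)$.

\begin{theorem}[{\cite[Theorems 2.4, 2.5 and Section 3.1]{F1}}]\label{thm:F1}
The system has a solution with continuous kernels, satisfying
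$|R_\theta(t,s)|,|R_\eta(t,s)|\le\Phi(t-s)$ for a continuous function $\Phi$, with
the following property. Almost surely, $\widehat\alpha^t\to\alpha^t$ uniformly on
bounded intervals, and for any $t_1,\ldots,t_m$ the empirical law of
$(\theta_j^*,(\theta_j^{t_i},b_j^{t_i},F_j(\bth^{t_i}))_{i\le m})$ converges in $W_2$
to the law of $(\theta^*,(\theta^{t_i},b^{t_i},F^{t_i})_{i\le m})$.
\end{theorem}

The statement in \cite{F1} omits $b$ and $F$, but its proof covers them. The
Brownian increments are part of the side information in the state evolution used for
Lemma 4.1 there, and the discretization errors in Lemmas 4.5 and 4.6 are bounded under
couplings that share the Brownian motion. Then $F^t$ is recovered from $(\theta,b)$ by
averaging (\ref{eq:dmft}) over $[t,t+h]$, with mean squared error tending to 0 with
$h$, uniformly in $d$.

\subsection{The long-time limits}

A \emph{limit process} is a vector $\alpha$ together with a process
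$(\theta^*,\vt^t,\sF^t)_{t\in\R}$ such that, along some $t_k\to\infty$, we have
$\alpha^{t_k}\to\alpha$ and the finite-dimensional laws of
$(\theta^*,\theta^{t_k+t},F^{t_k+t})$ converge weakly to those of
$(\theta^*,\vt^t,\sF^t)$. Given $\alpha$ and $\gamma>0$, define the scalar posterior
\[\sP(\d\theta\mid r)\propto g(\theta,\alpha)e^{-\gamma(\theta-r)^2/2}\d\theta,\]
with mean $f(r)$ and variance $v(r)$, so that $f'=\gamma v$. Below, $Z$ denotes an
independent standard Gaussian variable.

\begin{theorem}\label{thm:eq}
Every sequence $t_k\to\infty$ has a subsequence that defines a limit process. Every
limit process is stationary and reversible. Let $\cI$ be its shift-invariant
$\sigma$-field, and set
\[V=\E\Var(\vt^0\mid\cI),\qquad\gamma=\frac\delta{\sigma^2+V},\qquad
r=\E[\vt^0+\gamma^{-1}\sF^0\mid\cI].\]
\begin{enumerate}[(a)]
\item (TAP equations) Given $\cI$, the law of $\vt^0$ is $\sP(\,\cdot\mid r)$. Also
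$\cG(\alpha,\sP(\vt^0))=0$.
\item (Fluctuation-dissipation) The function $c(t)=\E\vt^t\vt^0$ is completely
monotone, and $R_\theta(t_k+t,t_k+s)\to-c'(t-s)$ weakly in $s$ on bounded intervals.
There is a completely monotone $M$ with $M(0)=\delta\beta-\gamma$ and $M(\infty)=0$
such that, for $t\ge0$,
\begin{equation}\label{eq:gle}
\d\vt^t=\Big[\psi(\vt^t,\alpha)+\gamma(r-\vt^t)-\int_0^tM(t-s)\d\vt^s+\xi^t\Big]\d t
+\sqrt2\,\d\sB^t.
\end{equation}
Here $\sB$ is a Brownian motion, $\xi$ is centered Gaussian with
$\E\xi^t\xi^s=M(|t-s|)$, and $\sB$, $\xi$ and $(\cI,\vt^0)$ are independent.
\item (Stability) For $h\ge0$ let $V_h=\E\Var(\vt^0\mid r,\,h\vt^0+\sqrt hZ)$. Then
\begin{equation}\label{eq:stab}
V_h\ge\frac\delta{\gamma+h}-\sigma^2\quad\text{for all }h\ge0,
\qquad\text{and}\qquad\kappa:=\frac{\gamma^2}\delta\,\E v(r)^2\le1.
\end{equation}
\end{enumerate}
\end{theorem}

In the original system, (a) says that the average $\mathbf m$ of $\bth^t$ over a long
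and late time window satisfies $\mathbf m\approx f(\mathbf m+\gamma^{-1}F(\mathbf m))$;
see Lemma \ref{lem:avg}. The next theorem is our main result.

\begin{theorem}\label{thm:rs}
For every limit process, either $\kappa=1$, or $(\theta^*,r)$ has the law of
$(\theta^*,\theta^*+Z/\sqrt{\gamma_*})$, where
\begin{equation}\label{eq:rs}
\gamma=\frac\delta{\sigma^2+\E v(r)},\qquad
\gamma_*=\frac\delta{\sigma^2+W},\qquad W=\E(\theta^*-f(r))^2.
\end{equation}
If $\kappa<1$, then $W$ is the limiting error of the time average:
\[\lim_{S\to\infty}\limsup_{k\to\infty}
\Big|\E\Big(\theta^*-\frac1S\int_{t_k}^{t_k+S}\theta^t\d t\Big)^2-W\Big|=0.\]
\end{theorem}

The equations (\ref{eq:rs}) are the replica-symmetric equations obtained in \cite{F2}
under an LSI. When they have no solution that satisfies (\ref{eq:stab}) with
$\kappa<1$, the theorem shows that the dynamics tunes itself to $\kappa=1$.

\subsection{Empirical Bayes learning}

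Let $\mmse(\gamma)=\E\Var(\theta^*\mid\theta^*+Z/\sqrt\gamma)$. The fixed points of the
state evolution of Bayes-AMP are the zeros of
\[\Delta(\gamma)=\mmse(\gamma)-\delta/\gamma+\sigma^2.\]
Let $\gamma_\alg$ be the smallest zero and $\gamma_+$ the largest. AMP attains the error
$\mmse(\gamma_\alg)$, which is the Bayes risk when $\gamma_\alg=\gamma_+$ \cite{BKMMZ}.
The opposite case, with a non-degeneracy condition that holds for almost every
$\sigma$ by Sard's theorem, is
\begin{equation}\label{eq:H}\tag{H}
\gamma_\alg<\gamma_+,\qquad\Delta'(\gamma_+)>0.
\end{equation}
For example, take $g_*=(1-\rho)\delta_0+\rho\,\mathrm{Unif}[-1,1]$ with $\rho$ small.
Then $\gamma\mmse(\gamma)$ exceeds $2\rho$ at $\gamma=7$ and tends to $\rho$ at infinity
\cite{WV}. So (\ref{eq:H}) holds for $\delta\in(\rho,2\rho)$ and almost every small
$\sigma$. The same is true after convolving $g_*$ with a narrow Gaussian.

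Now let $g_*$ be any law on $[-B,B]$, possibly discrete. A \emph{sieve of resolution
$\epsilon$} consists of an $\epsilon$-net $a_1,\ldots,a_N$ of $[-B,B]$ and numbers
$\tau_0,\lambda\in(0,\epsilon]$. It defines the model
\[g(\theta,\alpha)=\sum_{i=1}^N\omega_i\varphi_{\tau_0}(\theta-a_i),\qquad
\omega_i=\frac{e^{\alpha_i}}{\sum_le^{\alpha_l}},\qquad
Q(\alpha)=-\frac\lambda N\sum_{i=1}^N\log\omega_i\]
on $\{\alpha:\sum_i\alpha_i=0\}\cong\R^{N-1}$, which satisfies Assumption
\ref{as:prior}. Let $\mathrm{Err}(t)$ be the almost-sure limit of
$W_2(g(\,\cdot\,,\widehat\alpha^t),g_*)$ as $n,d\to\infty$.

\begin{theorem}\label{thm:eb}
Let $g_*$ be supported in $[-B,B]$.
\begin{enumerate}[(a)]
\item Suppose $\delta>32/e^2$ or $\sigma^2>8B^2/e^2$. Then $\gamma_\alg=\gamma_+$. For
each $\iota>0$ there is $\epsilon>0$ such that, for every sieve of resolution
$\epsilon$ and every start, $\limsup_{t\to\infty}\mathrm{Err}(t)\le\iota$, and every
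limit process has $\kappa<1$ and $|W-\mmse(\gamma_\alg)|\le\iota$.
\item Suppose (\ref{eq:H}) holds and the support of $g_*$ has an accumulation point in
$(-B,B)$. Then there are $\epsilon,c>0$ such that
$\liminf_{t\to\infty}\mathrm{Err}(t)\ge c$ for every sieve of resolution $\epsilon$ and
every uninformative start.
\end{enumerate}
\end{theorem}

\subsection{Comparison with Approximate Message Passing}

The last two results concern ordinary Langevin dynamics with the true prior $g=g_*$.

\begin{theorem}\label{thm:hard}
If $g=g_*$, condition (\ref{eq:H}) holds, and the start is uninformative, then
$\liminf_{t\to\infty}W_1(\sP(\theta^t),g_*)>0$.
\end{theorem}

Thus even the histogram of the coordinates of $\bth^t$ stays wrong. For a posterior
sample this histogram tends to $g_*$, and the marginals computed by AMP are calibrated
in all regimes \cite{CFLM}. Condition (\ref{eq:H}) covers the hard phase, and also the
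adjacent region where there are several fixed points but AMP attains the Bayes risk. The
failure can also persist where AMP recovers the signal.

\begin{theorem}\label{thm:gap}
Let $\X$ be Gaussian, $\delta\in(0,1)$, and $\bth^0\sim\N(0,\I)$ independent of
$\bth^*$. There is $\ell=\ell(\delta)>0$ such that for every $\iota>0$ one can choose
$\sigma>0$ and a finite Gaussian mixture $g=g_*$ for which
\[\mmse(\gamma_\alg)\le\iota,\qquad
\lim_{n,d\to\infty}\P\Big[\inf_{t\le e^d}|\bth^t-\bth^*|\ge\ell\sqrt d\Big]=1.\]
\end{theorem}

\section{Convergence to a local equilibrium}

We establish Theorem \ref{thm:eq} in four steps.

\subsection{Step 1: Entropy production and reversibility}

\begin{lemma}\label{lem:rev}
The quantities $|\alpha^t|,\|\theta^t\|,\|F^t\|$ are bounded, $\dot\alpha^t\to0$, and
\begin{equation}\label{eq:holder}
\|\theta^t-\theta^s\|^2+\|F^t-F^s\|^2\le C|t-s|.
\end{equation}
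Fix $s_1,\ldots,s_m\in\R$. As $t\to\infty$, the law of
$(\theta^*,(\theta^{t+s_i},F^{t+s_i})_i)$ is within $o(1)$ in $W_2$ of that of
$(\theta_J^*,(\tilde x_J^{s_i},F_J(\tilde\x^{s_i}))_i)$. Here the data are fixed, the
dimension $d$ depends on $t$, the index $J$ is uniform on $\{1,\ldots,d\}$, and
$\tilde\x$ is a stationary reversible diffusion with noise $\sqrt2\,\d\b$.
\end{lemma}
\begin{proof}
Let $\pi_t(\x)=e^{-\beta|\y-\X\x|^2/2}\prod_jg(x_j,\alpha^t)$, and let
$\d\x^t=\nabla\log\pi_t(\x^t)\d t+\sqrt2\,\d\b^t$ with $\x^0=\bth^0$. By Gronwall's
lemma, Theorem \ref{thm:F1} holds for $\x^t$ as well. Fix a typical realization of the
data and of $\bth^0$, so that $\|\X\|_{\rm op}\le C$ and $|\y|^2+|\bth^0|^2\le Cd$.
Write $\langle\cdot\rangle$ for the expectation over $\b$. Since
$\langle|\x^t|^4\rangle\le C_td^2$, the empirical laws also converge in $W_2$ after
averaging over $\b$.

Let $q_t$ be the density of $\x^t$, which is positive and $C^2$ for $t>0$. Put
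\[\mathcal E_d(t)=\frac1d\int q_t\log\frac{q_t}{\pi_t}+Q(\alpha^t),\qquad
I_d(t)=\frac1d\int q_t\Big|\nabla\log\frac{q_t}{\pi_t}\Big|^2.\]
We have $\mathcal E_d(t)\ge Q(\alpha^t)$ because $\int\pi_t\le1$. By Girsanov's theorem,
the relative entropy of $q_1$ with respect to $\N(\bth^0,2\I)$ is at most $Cd$, so
$\mathcal E_d(1)\le C$. The entropy dissipation identity reads
\[\mathcal E_d(T)-\mathcal E_d(1)=-\int_1^T
\big[I_d(t)+\dot\alpha^t\cdot\cG(\alpha^t,\sP(x_J^t))\big]\d t.\]
With $I=\liminf_dI_d$, Fatou's lemma gives
$Q(\alpha^T)+\int_1^T(I(t)+|\dot\alpha^t|^2)\d t\le C$ for all $T$.

Hence $\alpha^t$ is bounded, and so $\theta\psi(\theta,\alpha^t)\le C-c\theta^2$. Since
$\x\cdot F(\x)\le\beta|\y|^2/4$, It\^o's formula gives
$\sup_t\langle|\x^t|^2\rangle\le Cd$. This yields the moment bounds and
(\ref{eq:holder}). Then $\dot\alpha^t$ is uniformly continuous and square integrable,
so it tends to 0.

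For the last claim we may assume $s_i\ge0$. Choose $t'\in[t-1,t]$ with
$I(t')\le\int_{t-1}^tI$. Then choose $d$ such that $I_d(t')\le I(t')+1/t$ and the
averaged empirical law at the times $t+s_i$ is within $1/t$ of its limit. Starting from
$\x^{t'}$ at time $t'$, run $\d\tilde\x=\nabla\log q_{t'}(\tilde\x)\d s+\sqrt2\,\d\b$
with the same $\b$. This diffusion is symmetric with respect to the probability measure
$q_{t'}$, so it is non-explosive, stationary and reversible. As $\nabla\log\pi_t$ is
uniformly Lipschitz, Gronwall's lemma gives, for $0\le s\le S$,
\[d^{-1}\langle|\x^{t'+s}-\tilde\x^{t'+s}|^2\rangle
\le C_S\Big(I_d(t')+\sup_{s'\le S}|\alpha^{t'+s'}-\alpha^{t'}|^2\Big)\to0.\qedhere\]
\end{proof}

By the lemma and a diagonal argument, limit processes exist along subsequences, and they
are stationary and reversible. We also get $\cG(\alpha,\sP(\vt^0))=0$, because
$\nabla_\alpha\log g$ is Lipschitz. For bounded continuous $\phi$, the spectral theorem
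for $\tilde\x$ shows that $\E\phi(\vt^t)\phi(\vt^0)$ is a limit of completely monotone
functions. Removing the truncation, $c$ is completely monotone, and $c(0)-c(\infty)=V$ by
the ergodic theorem.

Subtracting the equation of $\tilde\x$ from its time reversal writes
$\sqrt2(\tilde x_J^s-\tilde x_J^0)$ as a difference of two $\N(0,s)$ variables. Therefore
\begin{equation}\label{eq:ui}
\{(\theta^{t_k+s}-\theta^{t_k})^2\}_{k\ge1}\text{ is uniformly integrable for each }s.
\end{equation}

\subsection{Step 2: The response kernels and the cavity field}

Fix a limit process and write $\psi=\psi(\,\cdot\,,\alpha)$. By (\ref{eq:holder}), time
integrals are approximated by Riemann sums uniformly in $k$, so they converge in law
jointly with the process. For $s\le t$ define
\begin{equation}\label{eq:fb}
\sqrt2(\sB^t-\sB^s)=\vt^t-\vt^s-\int_s^t(\sF+\psi(\vt)),\qquad
\sqrt2(\bar\sB^t-\bar\sB^s)=\vt^s-\vt^t-\int_s^t(\sF+\psi(\vt)).
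\end{equation}
Then $\sB$ is the limit of the shifted $b$. It is a Brownian motion whose increments after
time $s$ are independent of the process before $s$, and we take continuous versions of
$\sB$ and $\vt$. By reversibility, $\bar\sB$ is a Brownian motion whose increments before
time $t$ are independent of the process after $t$.

The terms $\sqrt2\,\d b$ and $u\,\d t$ enter (\ref{eq:dmft}) in the same way. So Gaussian
integration by parts gives
$\E\theta^t(b^{s_2}-b^{s_1})=\sqrt2\int_{s_1}^{s_2}R_\theta(t,s)\d s$ for $s_1<s_2\le t$.
Passing to the limit and subtracting the two equations in (\ref{eq:fb}),
\[\int_{s_1}^{s_2}R_\theta(t_k+t,t_k+s)\d s\to
\tfrac1{\sqrt2}\E\vt^t(\sB^{s_2}-\sB^{s_1})=\E\vt^t(\vt^{s_2}-\vt^{s_1})
=\int_{s_1}^{s_2}R(t-s)\d s,\qquad R:=-c'.\]
With the bound $\Phi$, this is the weak convergence in (b). It also shows that $R$ is
bounded.

On a bounded interval, the Volterra operators with kernels $R_\theta(t_k+\cdot,t_k+\cdot)$
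therefore converge to convolution with $R$, pointwise and boundedly on each bounded
function. So do their powers. By (\ref{eq:R}),
$R_\eta=\delta\beta^2\sum_{j\ge1}(-\beta)^{j-1}R_\theta^j$ as operators, and the terms
decay factorially, uniformly in $k$. Hence $R_\eta(t_k+t,t_k+s)\to H(t-s)$ weakly in $s$,
where $H$ is continuous and
\[\widehat H=\delta\beta^2\widehat R/(1+\beta\widehat R).\]
The function $\widehat R$ is Stieltjes: it is nonnegative on $(0,\infty)$, analytic off
$(-\infty,0]$, and maps the upper half-plane to the lower one \cite[Chapter 7]{SSV}. The
function $\widehat H$ inherits these properties, so $H$ is completely monotone. Also
$\int_0^\infty H=\delta\beta^2V/(1+\beta V)=\delta\beta-\gamma$. Set
$M(t)=\int_t^\infty H$. Then $M(0)>0$, since $\vt$ is not constant, and
\begin{equation}\label{eq:laplace}
\gamma+\lambda\widehat M(\lambda)=\delta\beta-\widehat H(\lambda)
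=\frac\delta{\sigma^2+c(0)-\lambda\widehat c(\lambda)}.
\end{equation}

For $s\le t$ define the cavity field
\[U_s^t=\sF^t+\delta\beta\vt^t-\int_s^tH(t-s')\vt^{s'}\d s'.\]
It is the limit in law of shifts of
$F^t+\delta\beta\theta^t-\int_s^tR_\eta(t,s')\theta^{s'}\d s'$. By (\ref{eq:F}), the
latter is a function of $\theta^*$, $u^t$ and the path of $\theta$ up to time $s$. These
variables, for all $t\ge s$, are jointly independent of the increments of $b$ after $s$.
Independence passes to weak limits. So $\sB$ is a Brownian motion in the enlarged filtration
\[\cF_s=\sigma\big(\theta^*,\ (\vt^{s'},\sF^{s'})_{s'\le s},\ (U_s^t)_{t\ge s}\big).\]
On the other hand, $U_s^t$ is by definition a function of the process after time $s$.
\emph{Thus $s\mapsto U_s^t$ is adapted both to a forward filtration for $\sB$ and to a
backward filtration for $\bar\sB$.} Up to null sets, $\cI$ is contained in both at all
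times.

\subsection{Step 3: Identification of the limit}

Fix $0=s_1<\cdots<s_m$. For $s\le0$ consider the vectors
\[U_s=(U_s^{s_i})_i,\qquad M_s=(M(s_i-s))_i,\qquad Y_s=U_s-M_s\vt^s.\]
Note that $\dot U_s=\dot M_s\vt^s$. Let $\Psi(x,y)$ be $C^2$ with bounded first and second
derivatives, and put $\Psi_s(x,z)=\Psi(x,z-M_sx)$. In It\^o's formula for
$\Psi(\vt^s,Y_s)=\Psi_s(\vt^s,U_s)$, the terms $\partial_s\Psi_s$ and
$\dot U_s\cdot\nabla_z\Psi_s$ cancel. The remaining drift is
\[A_s=(\sF^s+\psi(\vt^s))\,\partial_x\Psi_s(\vt^s,U_s)+\partial_x^2\Psi_s(\vt^s,U_s).\]
By Step 2 we may apply It\^o's formula in either direction of time, and by (\ref{eq:fb})
the drift is $A_s$ in both. Thus
\[\E[\Psi(\vt^0,Y_0)-\Psi(\vt^s,Y_s)\mid\cI]=\int_s^0\E[A_{s'}\mid\cI]\d s'
=\E[\Psi(\vt^s,Y_s)-\Psi(\vt^0,Y_0)\mid\cI].\]
All three expressions must vanish. Since $s\mapsto A_s$ is continuous in $L^1$,
\begin{equation}\label{eq:two}
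\sP(\vt^s,Y_s\mid\cI)\text{ does not depend on }s\le0,\qquad\E[A_0\mid\cI]=0.
\end{equation}

As $s\to-\infty$, $Y_s$ converges in $L^2$ to $(U_{-\infty}^{s_i})_i$. The process
$t\mapsto U_{-\infty}^t$ is stationary given $\cI$. Average the first statement of
(\ref{eq:two}) over $s\in[-S,0]$ and use the ergodic theorem. For bounded Lipschitz
$\phi,\chi$ this gives
\[\E[\phi(\vt^0)\chi(Y_0)\mid\cI]
=\E[\phi(\vt^0)\mid\cI]\;\E[\chi((U_{-\infty}^{s_i})_i)\mid\cI].\]
So, given $\cI$, the process $\xi^t:=U_0^t-M(t)\vt^0-\gamma r$, $t\ge0$, is stationary
and independent of $\vt^0$. It is centered, because $\xi^0=\sF^0+\gamma\vt^0-\gamma r$.

Take $\Psi=\phi(x)$ with $\phi'\in C_c^\infty$ in the second statement of (\ref{eq:two}).
The independence just shown gives
\[\E[\phi''(\vt^0)+(\gamma(r-\vt^0)+\psi(\vt^0))\phi'(\vt^0)\mid\cI]=0.\]
The conditional law $p$ of $\vt^0$ therefore solves $p'=(\gamma(r-x)+\psi(x))p$ in the
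sense of distributions. This proves (a).

Next take $\Psi=e^{\mathrm ia\cdot y}$, and let
$\chi(a)=\E[e^{\mathrm i\sum_ja_j\xi^{s_j}}\mid\cI]$. By (a),
$\gamma(r-\vt^0)+\psi(\vt^0)$ has conditional mean 0. After dividing by $a\cdot M_0$,
(\ref{eq:two}) becomes
\[\partial_{a_1}\chi(a)=-\Big(\sum_ja_jM(s_j)\Big)\chi(a),\]
and this extends to $a\cdot M_0=0$ by continuity. Integrate in $a_1$, and use
stationarity and induction on $m$. It follows that $\xi$ is conditionally Gaussian with
covariance $M(|t-s|)$. The definition of $\xi$ and an integration by parts give
$\sF^t=\gamma(r-\vt^t)+\xi^t-\int_0^tM(t-s)\d\vt^s$. Since $\cI$, $\vt^0$ and $\xi$ are
$\cF_0$-measurable, this proves (b).

\subsection{Step 4: The stability inequalities}

The first inequality in (\ref{eq:stab}) is an equality at $h=0$, and it is trivial for
$h\ge\delta\beta-\gamma$. Any other $h$ equals $\lambda\widehat M(\lambda)$ for some
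$\lambda>0$. Condition on $r$, and let $\tilde f(y)=\E[\vt^0\mid h\vt^0+\sqrt hZ=y]$. By
(\ref{eq:laplace}) it suffices to show, for the solution of (\ref{eq:gle}), that
\begin{equation}\label{eq:var}
\int_0^\infty\lambda e^{-\lambda t}\,\E\vt^t\vt^0\,\d t\ge\E\tilde f(h\vt^0+\sqrt hZ)^2.
\end{equation}

Suppose first that $M(t)=\sum_ia_i^2e^{-\nu_it}$ is a finite sum. Consider the diffusion
\[\d\vt=\Big[\psi(\vt)+\gamma(r-\vt)+\sum_ia_i(x_i-a_i\vt)\Big]\d t+\sqrt2\,\d\sB,\qquad
\d x_i=-\nu_i(x_i-a_i\vt)\d t+\sqrt{2\nu_i}\,\d\sB_i.\]
It is reversible for the law in which $\vt\sim\sP(\,\cdot\mid r)$ and the $x_i-a_i\vt$ are
independent standard Gaussians. Solving for $x_i-a_i\vt$ shows that, under this law, $\vt$
satisfies (\ref{eq:gle}). If $\mathrm L$ is the generator, the left side of (\ref{eq:var})
equals $\E[\vt\,(1-\mathrm L/\lambda)^{-1}\vt]$. For any smooth Lipschitz function
$\chi(x)$, this is at least
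\begin{equation}\label{eq:test}
2\E\vt\chi-\E\chi^2-\lambda^{-1}\sum_i\nu_i\E(\partial_i\chi)^2.
\end{equation}
Let $\ell_i=a_i\lambda/(\lambda+\nu_i)$ and $Y=\sum_i\ell_ix_i$. Then
$\sum_i\ell_ia_i=h$, and $h':=\lambda^{-1}\sum_i\nu_i\ell_i^2$ equals $h-\sum_i\ell_i^2$.
So $Y'=Y+\sqrt{h'}Z$ is $h\vt$ plus an independent $\N(0,h)$ variable. Choose
$\chi=\chi(Y)=\E[\tilde f(Y')\mid Y]$. Then $\E\vt\chi=\E\tilde f(Y')^2$. Bessel's
inequality for the functions $1$ and $Z$ gives
$\E\chi^2+h'\E\chi'(Y)^2\le\E\tilde f(Y')^2$. So (\ref{eq:test}) is at least
$\E\tilde f(Y')^2$, which proves (\ref{eq:var}).

A general $M$ is a limit of such sums in $C^1$ on bounded intervals, since $H(0)<\infty$.
The corresponding solutions of (\ref{eq:gle}) converge in law by Gronwall's lemma. They all
have the same one-time marginal, so (\ref{eq:var}) passes to the limit.

Finally, the derivative of $V_h$ at $h=0$ is $-\E v(r)^2$ \cite{GWSV}. Differentiating the
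first inequality in (\ref{eq:stab}) at 0 gives $\kappa\le1$. This completes the proof of
Theorem \ref{thm:eq}.\qed

\section{Replica symmetry of strictly stable limits}

We turn to Theorem \ref{thm:rs}. Fix a limit process. By Assumption \ref{as:prior}, the
negative log-density of $\sP(\,\cdot\mid r)$ is a strongly convex function plus a bounded
function with bounded derivative, uniformly in $r$. So its centered moments are bounded
uniformly in $r$, and its mean lies within $C$ of the minimizer of the convex part. Thus
\begin{equation}\label{eq:f}
|f'|+|f''|\le C,\qquad|x-f(r)|\le C\big(1+|\gamma(r-x)+\psi(x,\alpha)|\big)
\quad\text{for all }x,r.
\end{equation}

\subsection{Time averages in Hilbert space form}

Fix $T$, and let $\cV\subset L^2\oplus\R$ be the closed span of $\{\zeta^t\}_{t\le T}$. It
is also the closed span of $\{w^t\}_{t\le T}$. Write $x_0$ for the $L^2$ component of
$x\in\cV$. The map $\beta\zeta^t\mapsto u^t$ extends to an isometry $\Gamma$ from $\cV$ onto
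the Gaussian space of $\{u^t\}_{t\le T}$. Let $\Gamma^*:L^2\to\cV$ be its adjoint.

Gaussian integration by parts gives $\Gamma^*\theta^t=\beta\int_0^tR_\theta(t,s)\zeta^s\d s$.
By (\ref{eq:R}), $\delta\beta-R_\eta=\delta\beta(1+\beta R_\theta)^{-1}$ as operators. So
(\ref{eq:F}) and (\ref{eq:zeta}) take a form with no memory terms:
\begin{equation}\label{eq:hilbert}
\zeta^t=\sqrt\delta\,w^t-\Gamma^*\theta^t,\qquad
F^t=\beta(\sqrt\delta\,\zeta_0^t+\Gamma\zeta^t).
\end{equation}
Take $T=t_k+S$, and let $m$ and $\bar F$ be the averages of $\theta^t$ and $F^t$ over
$[t_k,t_k+S]$. Put $\bar r=m+\bar F/\gamma$ and $a=\gamma V$, so that
$\delta-a=\gamma\sigma^2$. Averaging (\ref{eq:hilbert}) gives
\begin{equation}\label{eq:z}
\bar r=m+\sqrt\delta\,z_0+\Gamma z,\qquad\text{where}\quad
z=\frac{\sqrt\delta\,w-\Gamma^*m}{\delta-a},\quad w=(\theta^*-m,\sigma)\in\cV.
\end{equation}

\begin{lemma}\label{lem:avg}
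As $k\to\infty$ and then $S\to\infty$, $(\theta^*,\bar r)$ converges in law to
$(\theta^*,r)$, and $\|m-f(\bar r)\|\to0$.
\end{lemma}
\begin{proof}
As $k\to\infty$, $(\theta^*,m,\bar r)$ converges in law to the corresponding averages of the
limit process. As $S\to\infty$, these converge in $L^2$ to $(\theta^*,f(r),r)$, by the
ergodic theorem and Theorem \ref{thm:eq}(a). It remains to check that $(m-f(\bar r))^2$ is
uniformly integrable in $k$ for fixed $S$. By (\ref{eq:dmft}),
\[\gamma(\bar r-m)+\psi(m,\alpha)
=\frac{\theta^{t_k+S}-\theta^{t_k}-\sqrt2(b^{t_k+S}-b^{t_k})}S
+\frac1S\int_{t_k}^{t_k+S}[\psi(m,\alpha)-\psi(\theta^t,\alpha^t)]\d t.\]
Since $\psi$ is Lipschitz, the square of the right side is uniformly integrable by
(\ref{eq:holder}) and (\ref{eq:ui}). Now apply (\ref{eq:f}).
\end{proof}

Define the defect $e=\Gamma^*m-az\in\cV$. Then (\ref{eq:z}) can be rewritten as
\begin{equation}\label{eq:defect}
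\delta z=\sqrt\delta\,w-e,\qquad\bar r=\theta^*+\Gamma z-e_0/\sqrt\delta.
\end{equation}
The variable $\Gamma z$ is Gaussian and independent of $\theta^*$. So we must show that $e$
is small.

\subsection{Partial resampling of the field}

Let $K$ be a kernel on $[0,T]$ with $0\preceq K\preceq C_\eta$. On an enlarged probability
space, split $u=u'+u''$ into independent Gaussian processes with covariances $K$ and
$C_\eta-K$, independent of $(\theta^*,\theta^0,b)$. Let $P_K$ be the conditional expectation
given $(\theta^*,\theta^0,b,u')$, extended by the identity on the summand $\R$.

\begin{lemma}
For each $\rho\in[0,1]$ there is a unique such kernel $K=K_\rho$ with
$K(t,s)=\rho\beta^2\langle P_K\zeta^t,P_K\zeta^s\rangle$. It is continuous in $\rho$ in the
supremum norm, and $K_1=C_\eta$.
\end{lemma}
\begin{proof}
Let $\mathcal T(K)(t,s)=\beta^2\langle P_K\zeta^t,P_K\zeta^s\rangle$. Since $P_K$ is an
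orthogonal projection, $\rho\mathcal T$ maps the closed convex set
$\{0\preceq K\preceq C_\eta\}$ to itself. Regard $\zeta_0^t$ as a function of $u$. It depends
only on $u|_{[0,t]}$, and its functional derivative is bounded by $C_T$. We have
$\E[P_K\zeta_0^t\,P_K\zeta_0^s]=\E[\zeta_0^t(u)\zeta_0^s(\tilde u)]$, where $\tilde u$ is a
copy of $u$ with cross-covariance $K$. Gaussian interpolation in the cross-covariance gives
\[|\mathcal T(K)-\mathcal T(K')|(t,s)\le C_T\int_0^t\!\int_0^s|K-K'|.\]
So the $j^{\rm th}$ iterate of $\rho\mathcal T$ has Lipschitz constant at most
$(C_TT^2)^j/(j!)^2$. The contraction principle gives existence, uniqueness and continuity.
For $\rho=1$, the kernel $C_\eta$ is a fixed point.
\end{proof}

Write $P=P_{K_\rho}$ and $Y^\circ=Y-PY$. For $x\in\cV$, the variable $(\Gamma x)^\circ$ is
Gaussian and independent of $(\theta^*,\theta^0,b,u')$. Define
$\rn{x,x'}=\E(\Gamma x)^\circ(\Gamma x')^\circ$ and $\rn x^2=\rn{x,x}$. By the choice of
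$K_\rho$,
\begin{equation}\label{eq:norm}
\rn x^2=\|x\|^2-\rho\|Px\|^2=(1-\rho)\|Px\|^2+\|x_0^\circ\|^2\ge(1-\rho)\|x\|^2.
\end{equation}
For fixed $x$, the quantity $\rn x$ is continuous in $\rho$ and vanishes at $\rho=1$. This is
clear on the span of the $\zeta^t$, and it extends to $\cV$ because $\rn x\le\|x\|$.

The conditional expectation of $(\Gamma x)^\circ$ given $(\theta^*,\theta^0,b,u)$ lies in the
range of $\Gamma$, and $m-\Gamma\Gamma^*m$ is orthogonal to this range. Hence
\begin{equation}\label{eq:stein}
\E[m(\Gamma x)^\circ]=\rn{\Gamma^*m,x}.
\end{equation}

\begin{lemma}\label{lem:rigid}
Suppose that $\bar\kappa<1$ and
\[\|m-f(\bar r)\|\le\eps,\qquad|\E f'(\bar r)-a|\le\eps,\qquad
\E f'(\bar r)^2\le\bar\kappa\delta.\]
If $0<\eps\le\eps_0$, then $\|e\|\le C\eps^{1/3}$. The constants $\eps_0,C$ depend only on
$\delta$, $\bar\kappa$ and upper bounds for $\|w\|$, $|f'|$, $|f''|$. In particular, they do
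not depend on $T$.
\end{lemma}
\begin{proof}
Let $N=\rn z+\rn e$, a function of $\rho$, and suppose $N\le1$. By (\ref{eq:defect}) and
(\ref{eq:norm}),
\[\bar r^\circ=(\Gamma z)^\circ-e_0^\circ/\sqrt\delta,\qquad\|e_0^\circ\|\le\rn e,\qquad
\|\bar r^\circ\|\le CN.\]
Let $D=f'(P\bar r)$. Then $|\E D-a|\le\eps+CN$ and $\|D\|\le\sqrt{\bar\kappa\delta}+CN$. Write
$f(\bar r)-f(P\bar r)=(D+E)\bar r^\circ$, where $|E|\le C\min(1,|\bar r^\circ|)$, so that
$(\E E^4)^{1/4}\le CN^{1/2}$. For any $x\in\cV$, the Gaussian variable $(\Gamma x)^\circ$ is
independent of $P\bar r$. Hence
\begin{equation}\label{eq:DE}
\|D(\Gamma x)^\circ\|=\|D\|\,\rn x,\qquad\|E(\Gamma x)^\circ\|\le CN^{1/2}\rn x.
\end{equation}

\noindent\textbf{Bound of $\rn e$.} By (\ref{eq:stein}) and the definition of $e$,
\begin{align*}
\rn e^2=\E[m(\Gamma e)^\circ]-a\rn{z,e}
&\le\eps\rn e+\E[E\bar r^\circ(\Gamma e)^\circ]+(\E D-a)\rn{z,e}
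-\delta^{-1/2}\E[De_0^\circ(\Gamma e)^\circ]\\
&\le\rn e\Big(C\eps+CN^{3/2}+\sqrt{\bar\kappa}\,\rn e\Big).
\end{align*}
Since $\bar\kappa<1$,
\begin{equation}\label{eq:e}
\rn e\le C(\eps+N^{3/2}).
\end{equation}

\noindent\textbf{Bound of $\rn z$.} By (\ref{eq:DE}),
\[\|m^\circ\|\le\|m-f(P\bar r)\|\le\eps+\sqrt{\bar\kappa\delta}\,\rn z+CN^{3/2}+C\rn e.\]
By (\ref{eq:defect}) and (\ref{eq:norm}),
$\sqrt\delta\,\rn z\le\rn w+C\rn e\le C\sqrt{1-\rho}+\|m^\circ\|+C\rn e$. Using
$\bar\kappa<1$ again, together with (\ref{eq:e}), we get
$N\le C(\sqrt{1-\rho}+\eps+N^{3/2})$. So for some constant $c>0$,
\[N\le c\quad\Longrightarrow\quad N\le C(\sqrt{1-\rho}+\eps).\]

Now decrease $\rho$ from 1, where $N=0$, to $\rho=1-\eps^{4/3}$. For small $\eps$ the right
side stays below $c/2$, so by continuity $N$ never reaches $c$. At the endpoint
$N\le C\eps^{2/3}$, and (\ref{eq:e}) gives $\rn e\le C\eps$. Then (\ref{eq:norm}) gives
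$\|e\|\le\rn e/\sqrt{1-\rho}\le C\eps^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rs}]
If $\kappa\ne1$, then $\kappa<1$ by Theorem \ref{thm:eq}(c). We have $\E f'(r)=a$ and
$\E f'(r)^2=\kappa\delta$, and $\|w\|$ is bounded by Lemma \ref{lem:rev}. By Lemma
\ref{lem:avg}, the hypotheses of Lemma \ref{lem:rigid} hold with $\bar\kappa=(1+\kappa)/2$ and
$\eps\to0$, as $k\to\infty$ and then $S\to\infty$. Thus $\|e\|\to0$, and (\ref{eq:defect})
gives
\[\|\bar r-\theta^*-\Gamma z\|\to0,\qquad\|m-f(\theta^*+\Gamma z)\|\to0,\qquad
\delta\|z\|^2-\sigma^2-\|\theta^*-m\|^2\to0.\]
Since $\Gamma z\sim\N(0,\|z\|^2)$ is independent of $\theta^*$, all claims follow.
\end{proof}

\section{Calibration and consistency}

We now derive Theorems \ref{thm:hard} and \ref{thm:eb}.

\subsection{The true prior}

\begin{lemma}\label{lem:cmw}
For an uninformative start, every limit process with $\kappa<1$ has $W\ge\mmse(\gamma_\alg)$.
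\end{lemma}
\begin{proof}
The DMFT limit does not depend on the law of $\X$, so take $\X$ Gaussian. We use
\cite[Theorem 1]{CMW}. It applies to any estimator computed from $\y$ and an independent
i.i.d.\ vector by a fixed number of multiplications by $\X,\X^\top$ and coordinatewise
Lipschitz maps. It states that the limiting mean squared error is at least
$\mmse(\gamma_\alg)$.

A time average of the Euler scheme for the diffusion $\x^t$ of Lemma \ref{lem:rev} has this
form, up to an arbitrarily small error. Indeed, $\theta_j^0$ and finitely many increments of
$b_j$ can be approximated in $L^2$ by Lipschitz functions of one uniform variable. Let the step
size tend to 0, and use the last statement of Theorem \ref{thm:rs}.
\end{proof}

For a law $G$, a random variable $r$, and $\tau=\gamma^{-1/2}$, define
\[\Lambda(x)=\E\frac{\varphi_\tau(r-x)}{(G*\varphi_\tau)(r)}.\]
By uniqueness of Laplace transforms, applied to the measure
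$\varphi_\tau(r)\sP(\d r)/(G*\varphi_\tau)(r)$,
\begin{equation}\label{eq:unique}
\Lambda=1\text{ a.e.\ on an interval}\quad\Longrightarrow\quad r\sim G*\varphi_\tau.
\end{equation}

\begin{lemma}\label{lem:cal}
Assume (\ref{eq:H}). Define $v$, $V_h$ and $\kappa$ from the prior $g_*$ and a field
$r\sim g_*\!*\varphi_\tau$. If the first inequality in (\ref{eq:stab}) holds, with equality at
$h=0$, then $\gamma=\gamma_+$ and $\kappa<1$. If in addition $r=\theta^*+sZ$ for some $s\ge0$,
then $W=\mmse(\gamma_+)<\mmse(\gamma_\alg)$.
\end{lemma}
\begin{proof}
Here $V_h=\mmse(\gamma+h)$. So $\Delta(\gamma)=0$ and $\Delta\ge0$ on $[\gamma,\infty)$. As
$\Delta<0$ just to the left of $\gamma_+$, we must have $\gamma=\gamma_+$. Also
$\Delta'(\gamma)=\delta(1-\kappa)/\gamma^2$, so $\kappa<1$. If $r=\theta^*+sZ$, comparing
variances gives $s=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
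Otherwise some limit process has $\vt^0\sim g_*$. By Theorem \ref{thm:eq}(a), the density of
$\vt^0$ is $g_*\Lambda$ with $G=g_*$. So $r\sim g_*\!*\varphi_\tau$ by (\ref{eq:unique}). Lemma
\ref{lem:cal} gives $\kappa<1$, and then Theorem \ref{thm:rs} gives $r=\theta^*+sZ$ in law.
Hence $W<\mmse(\gamma_\alg)$, contradicting Lemma \ref{lem:cmw}.
\end{proof}

\subsection{Limits of fine sieves}

Take a sequence of sieves with resolution tending to 0, and a limit process for each. Put
$\tau^2=1/\gamma$, $\bar\tau^2=\tau^2+\tau_0^2$ and $G=\sum_i\omega_i\delta_{a_i}$. Given $r$,
let $x$ have law proportional to $\varphi_{\bar\tau}(r-x)G(\d x)$. Then
\[f(r)=\frac{\tau^2\E[x\mid r]+\tau_0^2r}{\bar\tau^2},\qquad
v(r)=\frac{\tau^2\tau_0^2}{\bar\tau^2}+\frac{\tau^4}{\bar\tau^4}\Var(x\mid r)\le\tau_0^2+B^2.\]
So $\gamma$ stays in a compact subset of $(0,\infty)$. The equation $\cG=0$ reads
$\P[x=a_i]=\omega_i+\lambda(\omega_i-1/N)$, which implies
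\begin{equation}\label{eq:kkt0}
\E\frac{\varphi_{\bar\tau}(r-a_i)}{(G*\varphi_{\bar\tau})(r)}\le1+\lambda
\quad\text{for all }i.
\end{equation}
By (\ref{eq:z}), $\|\bar r\|\le C(1+\|m\|)$, with $C$ independent of the sieve and the start.
By Lemma \ref{lem:avg}, $\|m\|\le B+C\tau_0^2\|\bar r\|+o(1)$. Hence $\|r\|\le C$ once $\tau_0$
is small.

Pass to a subsequence along which $G$, $\gamma$ and $\sP(r)$ converge, and use the same letters
for the limits. The functions $f$ are uniformly Lipschitz and the functions $v$ are uniformly
bounded. They converge locally uniformly to the posterior mean and variance for the prior $G$
at noise level $\tau$. So $V$, $\kappa$ and, in the same way, $V_h$ converge to the
corresponding quantities for $(G,\gamma,r)$. The relations $\delta\tau^2=\sigma^2+V$ and
(\ref{eq:stab}) persist. By (\ref{eq:kkt0}) and Fatou's lemma,
\begin{equation}\label{eq:kkt}
\Lambda\le1\text{ on }[-B,B].
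\end{equation}
If the limit has $\kappa<1$, then Theorem \ref{thm:rs} applies to all late terms of the
sequence. Their errors $W$ then converge, and in the limit
\begin{equation}\label{eq:rslim}
r=\theta^*+sZ,\qquad\delta s^2=\sigma^2+W,\qquad W=\E(\theta^*-f(r))^2.
\end{equation}
From now on, $x$ denotes a draw from the posterior of $G$ given $r$ at noise level $\tau$.

\begin{lemma}\label{lem:kappa}
Let $G$ be a law on $[-B,B]$. If (\ref{eq:kkt}) holds, then $\gamma^2\E v(r)^2\le32/e^2$.
\end{lemma}
\begin{proof}
Rescale so that $\tau=1$, and let $r_B$ be the point of $[-B,B]$ closest to $r$. Then
$v(r)^2\le\E[(r_B-x)^4\mid r]$. Put $l=\min(2,B-x)$. The function
$y\mapsto\min(y,B-x)_+^4e^{-ly}$ is largest at $y=l$. Also $l^4e^{-l^2/2}\le16/e^2$. Therefore
\[(r_B-x)_+^4\le\frac{16}{e^2}\,e^{l(r-x)-l^2/2}
=\frac{16}{e^2}\,\frac{\varphi_1(r-x-l)}{\varphi_1(r-x)}.\]
The last ratio has expectation $\int\Lambda(x+l)G(\d x)\le1$. The negative part is bounded in
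the same way.
\end{proof}

\begin{lemma}\label{lem:ident}
Suppose (\ref{eq:kkt}) and (\ref{eq:rslim}) hold, $\delta\tau^2=\sigma^2+V$, and
$2\gamma V<\delta$. Then $s=\tau$ and $G=g_*$.
\end{lemma}
\begin{proof}
Let $D=\E(r-x)^2=\E(r-f(r))^2+V$. Stein's lemma gives $W=\E(r-f(r))^2-s^2+2s^2\gamma V$. Since
$W-V=\delta(s^2-\tau^2)$, it follows that
\begin{equation}\label{eq:D}
D-s^2=(\delta-2\gamma V)(s^2-\tau^2).
\end{equation}

We obtain the opposite sign from the variational principle of rate-distortion theory. For a
coupling $(x',r)$ in which $x'$ has a law $G'$ on $[-B,B]$, let
$J_t=I(x';r)+\E(r-x')^2/(2t^2)$, where $I$ is mutual information. The Gibbs variational
principle, followed by Jensen's inequality and (\ref{eq:kkt}), gives
\[J_\tau\ge-\E\log\int e^{-(r-y)^2/2\tau^2}G'(\d y)\ge-\E\log\int e^{-(r-y)^2/2\tau^2}G(\d y).\]
The coupling $(x,r)$ attains the last expression, so it minimizes $J_\tau$. The same argument
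with $(g_*,s)$, for which $\Lambda\equiv1$, shows that $(\theta^*,r)$ minimizes $J_s$. Adding
the two comparisons gives $(D-s^2)(\tau^{-2}-s^{-2})\le0$. With (\ref{eq:D}) this forces
$s=\tau$.

Now $r\sim g_*\!*\varphi_\tau$, and (\ref{eq:kkt}) gives
$\int(g_*\!*\varphi_\tau)^2/(G*\varphi_\tau)=\int\Lambda\,\d g_*\le1$. So the two convolutions
are equal, and $G=g_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eb}]
(a) Consider any subsequential limit as above. If $\delta>32/e^2$, then Lemma \ref{lem:kappa}
gives $\kappa<1$. Also $2\gamma V\le2\sqrt{\kappa\delta}<\delta$, because $\delta>4$. Otherwise
$\delta\le32/e^2$ and $\sigma^2>8B^2/e^2>B^2$. As $v\le B^2$,
\[\kappa\le\frac{\delta B^2V}{(\sigma^2+V)^2}\le\frac{\delta B^2}{4\sigma^2}<1,\qquad
2\gamma V=\frac{2\delta V}{\sigma^2+V}<\delta.\]
In both cases (\ref{eq:rslim}) holds. Lemma \ref{lem:ident} gives $G=g_*$, $W=\mmse(\gamma)$
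and $\Delta(\gamma)=0$.

The same bounds on $\kappa$ apply at any zero of $\Delta$, with $G=g_*$ and
$r\sim g_*\!*\varphi_\tau$. They show that $\Delta'>0$ at every zero, so the zero is unique.
The sequence of sieves, starts and limit processes was arbitrary, and (a) follows.

(b) If the claim fails, there is a sequence with uninformative starts whose limit has $G=g_*$.
Since $\int\Lambda\,\d G=1$, (\ref{eq:kkt}) implies that $\Lambda=1$ almost everywhere with
respect to $g_*$. The function $\Lambda$ is analytic on $(-B,B)$, being a finite Laplace
transform times a Gaussian factor. By the assumption on the support, $\Lambda\equiv1$ there.
Then (\ref{eq:unique}) and Lemma \ref{lem:cal} give $\kappa<1$. So (\ref{eq:rslim}) holds, and
$W<\mmse(\gamma_\alg)$. This contradicts Lemma \ref{lem:cmw} for late terms of the sequence.
\end{proof}

\section{An exponential lower bound where AMP succeeds}

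It remains to prove Theorem \ref{thm:gap}. We choose small $p,q\le1/3$ depending on $\delta$,
then a large integer $L$, and finally a small $w$. Let $\nu$ be the law of
$\sum_{i=1}^Lq^iB_i$, with $B_i$ independent Bernoulli$(p)$ variables, and set
\[g=(1-p)\,\nu*\varphi_w+p\,\varphi_1,\qquad\sigma=w^4,\qquad\ell=q^L.\]
The atoms of $\nu$ are $\ell/2$-separated. Their masses are at most $\ell^D$, where
$D=\log(1-p)/\log q\in(0,1)$. In this section $C$ does not depend on $L$ or $w$, and statements
about the data hold with probability tending to 1.

\medskip\noindent\textbf{Step 1: AMP succeeds.}
Let $\tau\ge w/\sqrt q$, and pick the integer $l$ with $q^{l+1/2}\le\tau<q^{l-1/2}$. Set
$B_i=0$ for $i\notin[1,L]$. The possible values of $a=\sum_{i<l}q^iB_i$ are
$\tau/(2\sqrt q)$-separated. With probability at least $1-2p$, the variable $\theta^*$ comes
from the first component of $g$ and $B_l=0$. In that case
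$|\theta^*-a|\le\sqrt q\,\tau(2+|Z'|)$, with $Z'$ standard Gaussian.

Given $r=\theta^*+\tau Z$, estimate $\theta^*$ by the nearest possible value of $a$ if it is
within $A\tau$ of $r$, and by $r$ otherwise. The error never exceeds $\tau(A+|Z|)$. So the mean
squared error is at most
\[\tau^2\big(\E[(A+|Z|)^2\mathbf 1_{|Z|\ge A}]+o(1)\big)\quad\text{as }p,q\to0,\]
uniformly in $\tau,L,w$. Fix $A,p,q$ so that this is at most $\delta\tau^2/2$. Then every zero
$\tau^{-2}$ of $\Delta$ has $\tau^2\le\max(w^2/q,2\sigma^2/\delta)$. Since
$\mmse(\tau^{-2})\le\tau^2$, we get $\mmse(\gamma_\alg)\le\iota$ for small $w$.

\medskip\noindent\textbf{Step 2: A shell of small mass.}
Let $\mathcal L(\bth)$ be the $\N(\X\bth,\sigma^2\I)$ density at $\y$, and set
\[\pi=\mathcal L\,g^{\otimes d},\qquad
\cB=\{\bth:\ell\sqrt d\le|\bth-\bth^*|\le3\ell\sqrt d\}.\]
We claim that $\pi(\cB)\le(C\ell^{D(1-\delta)/2})^d$. Expand $g^{\otimes d}$ according to the
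set $S$ of coordinates drawn from $\varphi_1$, and let $\epsilon=\min(\delta,D(1-\delta))/2$.

Suppose $|S|\ge(\delta-\epsilon)d$. Bound the indicator of $\cB$ by
$e^{9d-|\bth-\bth^*|^2/\ell^2}$. This shows that the prior mass of $\cB$ under this term is at
most $C^d\ell^{|S|+D(d-|S|)}$. On $\cB$ we have $\E[\mathcal L(\bth)\mid\bth^*]\le\ell^{-n}$.
Markov's inequality bounds the sum of these terms as claimed.

Suppose $|S|<(\delta-\epsilon)d$. Write $\bth=\bth'+w\mathbf z$, where $\bth'$ takes atomic
values off $S$ and $\mathbf z$ is standard Gaussian off $S$. Then $\bth'-\bth^*$ lies in one of
at most $(2^L+1)^d$ subspaces, independent of $\X$, of dimension $k\le n-\epsilon d/2$. By a net
argument, the probability that $\|\X\|_{\rm op}\le3$ and $|\X\mathbf v|<c_L$ for some unit vector
$\mathbf v$ in a given subspace is at most $(C/c_L)^k(Cc_L)^n$. For small $c_L$, depending on
$L$, a union bound excludes this for all the subspaces. If $w$ is small, $\bth\in\cB$ and
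$|\mathbf z|^2\le d/w$, it follows that $|\y-\X\bth|\ge c_L\ell\sqrt d/4$. So these terms
contribute at most
\[\sigma^{-n}\big(e^{-d/(4w)}+e^{-c_L^2\ell^2d/(32\sigma^2)}\big),\]
which is less than $\ell^d$ for small $w$. This proves the claim.

\medskip\noindent\textbf{Step 3: The dynamics avoids the shell.}
Let $\pi_0$ be the normalized posterior density for the prior $\N(0,\I)$. Since $\delta<1$, the
eigenvalues of $\X\X^\top$ are bounded above and away from 0. So the normalizing constant of
$\pi_0$ is at least $e^{-Cd}$. As $g\ge p\varphi_1$, we obtain $\pi\ge e^{-Cd}\pi_0$.

Given the data, let $\mu_t$ be the density of $\bth^t$. Let $\mu_t^0$ be that of the Langevin
diffusion for $\pi_0$, also started from $\N(0,\I)$. The two drifts differ by at most $C/w^2$ in
each coordinate. So Girsanov's theorem gives
\[\int\mu_\sigma^4/(\mu_\sigma^0)^3\le e^{C\sigma d/w^4}=e^{Cd}.\]
The Gaussian law $\mu_t^0$ is stationary on $\ker\X$. In the remaining directions it relaxes at
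rate at least $c/\sigma^2$. At time $\sigma$ its variances thus differ from those of $\pi_0$ by
at most $e^{-c/\sigma}$, and its mean by at most $Ce^{-c/\sigma}\sqrt d$. The variances of
$\pi_0$ are at least $c\sigma^2$, so $\int(\mu_\sigma^0)^3/\pi_0^2\le e^{Cd}$. By
Cauchy-Schwarz, $\int\mu_\sigma^2/\pi\le e^{Cd}$.

The integral $\int\mu_t^2/\pi$ does not increase with $t$, because $\pi$ is invariant. For large
$L$ and all $t\ge\sigma$, Step 2 therefore gives
\[\mu_t(\cB)\le(e^{Cd}\pi(\cB))^{1/2}\le e^{-3d}.\]
So with probability tending to 1, $\bth^t\notin\cB$ at all times of a grid of spacing $e^{-d}$
in $[\sigma,e^d]$.

Finally, the drift of $|\bth^t|^2$ is at most $C_wd$. Hence $\sup_{t\le e^d}|\bth^t|\le de^{d/2}$
with probability tending to 1. The path then moves by less than $\ell\sqrt d$ between grid
times, by the Gaussian tail bound for Brownian increments. On $[0,\sigma]$, the projection of
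$\bth^t-\bth^*$ on $\ker\X$ starts with norm at least $\sqrt{(1-\delta)d}/2$ and moves by at most
$Cw^2\sqrt d$. So $|\bth^t-\bth^*|>3\ell\sqrt d$ on this interval. To come within $\ell\sqrt d$
of $\bth^*$, the path would later have to pass through distance $2\ell\sqrt d$. It would then
lie in $\cB$ at the preceding grid time, which we have excluded.\qed

\end{document}
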